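\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Hf}{\widehat{\mathit{HM}}}
\newcommand{\Hb}{\overline{\mathit{HM}}}

\begin{document}

\title{Almost existence of closed characteristics\\ in four-dimensional Liouville domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the almost existence theorem of Hofer--Zehnder and Struwe holds in every four-dimensional Liouville domain: in any one-parameter family of compact regular energy levels, almost every level carries a periodic orbit. In fact the least period is an integrable function of the energy. Nothing is assumed about the Hamiltonian, the topology of the levels, or the capacities and Floer homology of the domain. The result applies to all Stein surfaces, and to twisted cotangent bundles of surfaces of higher genus away from the zero section. These manifolds often have too much positive second homology for Seiberg--Witten theory to supply holomorphic curves. We remove that homology by cutting out immersed Lagrangian surfaces disjoint from the given levels, and find the curves in the cobordism that remains.
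\end{abstract}

\section{Introduction}

This paper is about the existence of closed characteristics on hypersurfaces that are not of contact type. Let $(X,\lambda)$ be a \emph{Liouville domain}: a compact connected manifold with a symplectic form $\omega=d\lambda$ whose Liouville vector field points outwards along $\partial X$. We allow $\partial X$ to be disconnected. By a \emph{shell} we mean an embedded copy $\cS\cong Y\times[a,b]$ in the interior of $X$, where $Y$ is a closed connected manifold of codimension one. Let $H:\cS\to[a,b]$ be the projection, and let
\[
\tau(s)\in(0,\infty]
\]
be the least period of a periodic orbit of the Hamiltonian vector field $X_H$ on $Y\times\{s\}$, with $\tau(s)=\infty$ if there is none. Every component of a compact regular level of a Hamiltonian lies in such a shell.

\begin{question}\label{q1}
Is $\tau(s)$ finite for almost every $s$?
\end{question}

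For domains in $\R^{2n}$ the answer is `yes', by Hofer--Zehnder \cite{HZ87} and Struwe \cite{Str90}. It remains `yes' whenever the shell has finite Hofer--Zehnder capacity \cite{HZ94,MS05}. The usual ways to bound this capacity need a special feature of the ambient manifold or of the shell, such as displaceability \cite{Sch06}, holomorphic curves through generic points \cite{HV92,Lu06}, or algebraic structure on loop space homology \cite{Iri14}. In cotangent bundles one can also treat hypersurfaces that enclose the zero section \cite{HV88} and levels of Tonelli Hamiltonians \cite{Con06}. Finiteness of the capacity is listed as open in \cite{Open26} even for the disc cotangent bundle of a surface of genus at least two.

Rabinowitz Floer homology meets the same difficulty. In \cite{CFP10}, and in Merry's Lagrangian version \cite{Mer14}, the period is controlled by assuming that the hypersurface is of virtual contact type. Characteristics are then found from displaceability or from a computation of the homology. In dimension four, Taubes \cite{Tau07} removed every hypothesis of the second kind for a hypersurface of contact type, and Hutchings--Taubes \cite{HT09} extended this to stable hypersurfaces other than torus bundles. Our result removes the hypothesis on the hypersurface as well.

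\begin{thm}\label{thm:main}
Let $\cS\cong Y\times[a,b]$ be a shell in a four-dimensional Liouville domain. Then
\[
\int_a^b\tau(s)\,ds<\infty .
\]
In particular, $Y\times\{s\}$ carries a closed characteristic for almost every $s\in[a,b]$.
\end{thm}

Combining this with Sard's theorem, and covering the regular levels by countably many shells, gives the following.

\begin{cor}\label{cor:proper}
Let $H$ be a proper smooth function on the completion of a four-dimensional Liouville domain, or on a Stein surface with the symplectic form of an exhausting strictly plurisubharmonic function. Then for almost every $E\in\R$, every component of $H^{-1}(E)$ carries a non-constant periodic orbit.
\end{cor}

This includes arbitrary proper Hamiltonians on the cotangent bundle of any closed surface, and on any smooth affine algebraic surface.

\begin{rem}
Exactness cannot simply be dropped: Zehnder \cite{Zeh87} found a linear symplectic form on $\mathbb{T}^4$ and a shell with no closed characteristics at all. Further examples are in \cite{Ush12}. Nor can `almost every' be replaced by `every', as Remark \ref{rem:horo} shows.
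\end{rem}

\begin{rem}
The bound that we obtain for $\int\tau$ depends on the shell, so we do not prove that the Hofer--Zehnder capacity is finite. The proof is four-dimensional throughout. It concerns closed characteristics, and does not settle the corresponding question for the chords studied in \cite{Mer14}.
\end{rem}

\subsection{Twisted cotangent bundles}

Let $M$ be a closed surface of genus at least two with an area form $\sigma$. Equip $\pi:T^*M\to M$ with the twisted symplectic form $\omega=d\lambda_{\mathrm{can}}+\pi^*\sigma$. This form is not exact, but Theorem \ref{thm:main} still applies away from the zero section. No convexity in the fibres is needed, and Ma\~n\'e's critical value plays no role.

\begin{cor}\label{cor:twisted}
For every shell in $(T^*M,\omega)$ disjoint from the zero section, $\tau$ is integrable.
\end{cor}

\begin{proof}
By Moser's theorem, $\sigma$ is the area form of a metric of constant curvature $-\kappa^2$. The unit cotangent bundle has a coframe $e^1,e^2,\psi$ with
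\[
\lambda_{\mathrm{can}}=|p|\,e^1,\qquad \pi^*\sigma=e^1\wedge e^2,\qquad de^1=\psi\wedge e^2,\qquad d\psi=\kappa^2e^1\wedge e^2 .
\]
Off the zero section, $\lambda:=\lambda_{\mathrm{can}}+\kappa^{-2}\psi$ is a primitive of $\omega$. On $\{|p|=r\}$ one has $\lambda\wedge d\lambda=(r^2-\kappa^{-2})\,e^1\wedge\psi\wedge e^2$. Hence $\{\varepsilon\le|p|\le R\}$ is a Liouville domain whenever $\varepsilon<1/\kappa<R$; this is McDuff's example \cite{McD91}. Our shell lies in one of these domains.
\end{proof}

\begin{rem}\label{rem:horo}
The characteristic flow on $\{|p|=1/\kappa\}$ is the horocycle flow, which has no closed orbits. So $\tau$ can take the value $\infty$ in Theorem \ref{thm:main}.
\end{rem}

\subsection{The method of proof}

Suppose that for every compatible almost complex structure there is a holomorphic curve through a given point of the shell, with area bounded by a fixed constant. Stretching the shell in the direction of $H$ then produces closed characteristics on almost every level that the curves cross. This step is a version of Struwe's monotonicity argument. Stretching along hypersurfaces that are not stable has been used for almost existence by Fish--Hofer \cite{FH22} and by Prasad \cite{Pra24}. We work with currents, so no bound on the genus is needed.

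The difficulty is to find the curves. In dimension four they come from reducible solutions of the Seiberg--Witten equations, and a class of positive square in $H_2(X)$ destroys these solutions. For instance, Beiner \cite{Bei25} has shown that the ECH capacities of the disc cotangent bundle of an orientable surface of genus at least two are infinite. We therefore do not look for curves in $X$ itself. The argument has three steps.
\begin{enumerate}
\item By the Gromov--Lees $h$-principle, all the second homology of $X\setminus\cS$ is carried by immersed Lagrangian surfaces with a conical point. These have a convex neighbourhood $N$. The complement $W$ of $N$ is a symplectic cobordism whose intersection form vanishes identically (Section \ref{sec:cut}).
\item The reducible solutions on $W$ give a non-zero map in monopole Floer homology, provided one uses twisted coefficients. By the work of Hutchings and Taubes \cite{HT13}, this forces curves of bounded area through every point of $W$ (Section \ref{sec:sw}).
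\item We stretch the shell and pass to the limit (Section \ref{sec:stretch}).
\end{enumerate}
The first step is the main new idea. To make the concave end of $W$ connected, we let $N$ cross the shell along one thin tube. We shrink this tube to an arc before stretching.

\section{Preliminaries}\label{sec:prelim}

We use the following conventions.
\begin{itemize}
\item The Hamiltonian vector field is defined by $i_{X_H}\omega=-dH$. An almost complex structure $J$ is \emph{compatible} if $\omega(\cdot,J\cdot)$ is a Riemannian metric.
\item A cobordism $W$ from $Y_-$ to $Y_+$ has $\partial W=Y_+-Y_-$. In a symplectic cobordism $Y_+$ is convex and $Y_-$ is concave.
\item Floer homology is taken over $\Z_2$. We follow the notation of Kronheimer and Mrowka \cite{KM07}.
\end{itemize}

\subsection{Convex subdomains}

\begin{defn}
A \emph{convex subdomain} of $(X,\omega=d\lambda)$ is a compact submanifold $N$ of codimension zero in the interior of $X$, together with a primitive $\lambda_N$ of $\omega|_N$ whose Liouville vector field points outwards along $\partial N$.
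\end{defn}

The form $\lambda-\lambda_N$ is closed. We do \emph{not} require it to be exact, and this freedom is essential below.

We use Weinstein's handle attachment \cite{Wei91} in the following form. Let $\gamma$ be an embedded arc that meets a convex subdomain $N$ only at its endpoints, and leaves $N$ along the Liouville direction. Then every neighbourhood of $N\cup\gamma$ contains a convex subdomain which is a regular neighbourhood of $N\cup\gamma$. Indeed, arcs are isotropic, so by the isotropic neighbourhood theorem the germ of $X$ along $N\cup\gamma$ is that of $N$ with a $1$-handle attached. The handle can be taken arbitrarily thin.

\subsection{Holomorphic cycles}

Let $(Z,J,g)$ be an almost Hermitian manifold, whose fundamental form need not be closed. A \emph{$J$-cycle} is a closed, locally integer rectifiable $2$-current in $Z$ whose oriented tangent planes are almost everywhere complex lines. Proper holomorphic curves are examples. The mass $\|T\|$ of a $J$-cycle $T$ is obtained by integrating the fundamental form. We need two standard facts.
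\begin{description}
\item[(C1)] A $J$-cycle has density at least $1$ at every point $x$ of its support, and $\|T\|(B_r(x))\ge cr^2$ for $r\le r_0$. The constants $c,r_0>0$ are locally uniform in $x$ and in $(J,g)$. This is the monotonicity formula for semicalibrated cycles \cite{PR10}.
\item[(C2)] If $(J_k,g_k)\to(J,g)$ smoothly, then any sequence of $J_k$-cycles with bounded mass has a subsequence converging weakly to a $J$-cycle. This follows from the Federer--Fleming compactness theorem \cite[4.2.17]{Fed69} and Wirtinger's inequality. By (C1), a limit of points in the supports lies in the support of the limit.
\end{description}

\begin{lem}\label{lem:arc}
Let $T$ be a $J$-cycle of finite mass in $(Y\times(a,b))\setminus\gamma$, where $Y$ is closed and $\gamma=\{y_0\}\times(a,b)$. Then the extension of $T$ by zero is a $J$-cycle in $Y\times(a,b)$.
\end{lem}

\begin{proof}
The extension is rectifiable, so $\partial T$ is a locally flat $1$-cycle supported on $\gamma$. By the constancy theorem \cite[4.1.31]{Fed69}, $\partial T=m[\gamma]$ for some constant $m$. Let $h\in C_0^\infty((a,b))$ have integral $1$. The form $h(s)\,ds$ is closed, and it has compact support because $Y$ is closed. Thus $m=\partial T(h\,ds)=T(d(h\,ds))=0$.
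\end{proof}

\section{Cutting out the second homology}\label{sec:cut}

From now on $X$ has dimension four.

\begin{prop}\label{prop:carry}
Let $O$ be a connected open subset of the interior of $X$ with finitely generated homology. There is a connected convex subdomain $N\subset O$, with connected boundary, such that $H_k(N;\Z)\to H_k(O;\Z)$ is onto for $k=1,2$.
\end{prop}

\begin{proof}
Fix a small Darboux ball $B\subset O$ with its radial primitive $\lambda_B$. Let $A\in H_2(O;\Z)$, and represent it by a map from a closed connected oriented surface. After a homotopy, this map consists of the cone on a Legendrian knot $k\subset\partial B$ and a map $f:S\to O\setminus\operatorname{int}B$. Here $S$ is a compact surface with one boundary circle, $f^{-1}(B)=\partial S$, and near $\partial S$ the map $f$ parametrises the radial Lagrangian cylinder over $k$. We check that $f$ satisfies the two hypotheses of the relative $h$-principle for Lagrangian immersions.

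First, near $\partial S$ the differential of $f$ gives an isomorphism $TS\otimes\mathbb{C}\to f^*TX$. The only obstruction to extending it over $S$ lies in $H^2(S,\partial S;\pi_1U(2))=\Z$. Up to sign it is the difference between $\langle c_1(TX),A\rangle$ and the rotation number of $k$; compare \cite[Proposition 2.3]{Gom98}. Stabilising $k$ changes the rotation number by $1$ or $-1$, as we choose. So we may assume that the obstruction vanishes.

Second, since $\lambda-\lambda_B$ is exact on $B$ and $k$ is Legendrian,
\[
\int_Sf^*\omega=\pm\int_k\lambda=\pm\int_k\lambda_B=0 .
\]
The Gromov--Lees theorem, in its relative and $C^0$-dense form \cite[Chapter 16]{EM02}, now shows that $f$ is homotopic, relative to a neighbourhood of $\partial S$, to a Lagrangian immersion that is $C^0$-close to $f$. In particular, the immersion takes values in $O$ and meets $B$ only along $\partial S$.

Do this for a finite generating set of $H_2(O;\Z)$, using disjoint knots. After a small perturbation, the resulting surfaces $S_1,\dots,S_m$ meet themselves and each other in transverse interior double points.

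Form an abstract Weinstein domain $N'$ by attaching the disc bundles $D^*S_j$ to $B$ along the knots, and plumbing them at the double points; see \cite[Chapter 11]{CE12} for Weinstein structures. Its skeleton is the union of the $S_j$ and the cones on the knots. By the Lagrangian neighbourhood theorem, a neighbourhood of $B\cup\bigcup_jS_j$ in $N'$ embeds symplectically in $O$. The negative Liouville flow of $N'$ moves $N'$ into this neighbourhood. Its image is a convex subdomain of $O$ that carries $H_2(O;\Z)$.

Finally, attach $1$-handles along disjoint arcs representing generators of $H_1(O;\Z)$. The result is a connected four-dimensional Weinstein domain, so its boundary is connected.
\end{proof}

The next definition lists the topological properties needed in Section \ref{sec:sw}.

\begin{defn}\label{def:adm}
A compact oriented cobordism $W$ from $Y_-$ to $Y_+$ is \emph{admissible} if:
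\begin{enumerate}
\item $W$, $Y_-$ and $Y_+$ are connected and non-empty, and $b_1(Y_+)=0$;
\item $H_1(Y_-;\Q)\to H_1(W;\Q)$ is onto;
\item the intersection form on $H_2(W;\Q)$ is identically zero.
\end{enumerate}
\end{defn}

Let $\cS\cong Y\times[a,b]$ be a shell in $X$. Enlarging $X$ does not affect Theorem \ref{thm:main}, so we may make three changes.
\begin{itemize}
\item Attach Weinstein $1$-handles until $\partial X$ is connected.
\item Attach Weinstein $2$-handles along Legendrian knots of infinite order in $H_1(\partial X;\Z)$. Each lowers $b_1(\partial X)$ by one, so we can reach $b_1(\partial X)=0$.
\item Perturb $Y_+:=\partial X$ so that the contact form $\alpha_+:=\lambda|_{Y_+}$ is non-degenerate.
\end{itemize}
The intersection form on $H_2(X;\Q)$ is now non-degenerate.

The set $X_0:=\operatorname{int}X\setminus\cS$ has one or two components. Apply Proposition \ref{prop:carry} to each, and let $N_0$ be the union of the resulting subdomains. Fix $y_0\in Y$, and extend $\{y_0\}\times[a,b]$ within $X_0$ to an arc $\gamma$ with both ends on $\partial N_0$. For small $\rho>0$, let $N_\rho$ be a convex subdomain obtained by attaching a $1$-handle to $N_0$ inside the $\rho$-neighbourhood of $\gamma$. We perturb it so that its boundary contact form is non-degenerate. Set
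\[
W_\rho:=X\setminus\operatorname{int}N_\rho .
\]
The $N_\rho$ are regular neighbourhoods of the same set. Hence the $W_\rho$ are diffeomorphic to each other relative to $Y_+$.

\begin{lem}\label{lem:adm}
$W_\rho$ is an admissible cobordism from $\partial N_\rho$ to $Y_+$.
\end{lem}

\begin{proof}
All homology is rational in this proof. Condition (1) holds by construction.

If $\cS$ separates $X$, then $H_1(X)$ is generated by $H_1(X_0)$. If it does not, we need one more generator, namely a loop that crosses $\cS$ once, and $\gamma$ provides it. In both cases $H_1(N_\rho)\to H_1(X)$ is onto. By excision $H_1(W_\rho,\partial N_\rho)=H_1(X,N_\rho)=0$, which gives (2).

Let $I\subset H_2(X)$ be the image of $H_2(Y)$. It is isotropic, since $Y$ can be pushed off itself. Consider the exact sequence
\[
H_2(X_0)\to H_2(X)\to H_1(Y),
\]
in which the second map is intersection with $Y$. By Poincar\'e duality on $Y$, the kernel of that map is $I^\perp$. So every class in $I^\perp$ is carried by $X_0$, and hence by $N_\rho$. A class from $H_2(W_\rho)$ is orthogonal to all classes carried by $N_\rho$. Its image in $H_2(X)$ therefore lies in $(I^\perp)^\perp=I$. This proves (3).
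\end{proof}

\section{Holomorphic curves in admissible cobordisms}\label{sec:sw}

\subsection{The reducible solutions}

\begin{lem}\label{lem:spinc}
An admissible cobordism $W$ has a spin$^c$ structure $\fs$ for which $c_1(\fs)$ is torsion.
\end{lem}

\begin{proof}
Let $\fs_0$ be any spin$^c$ structure. For $A\in H_2(W;\Z)$ we have $\langle c_1(\fs_0),A\rangle\equiv A\cdot A=0$ modulo $2$. By the universal coefficient theorem there is $e\in H^2(W;\Z)$ with $2\langle e,A\rangle=\langle c_1(\fs_0),A\rangle$ for all $A$. Twist $\fs_0$ by $-e$.
\end{proof}

Fix such an $\fs$, and use its restrictions on $Y_\pm$. The cobordism map with constant coefficients may vanish because of the triple cup product of $Y_-$. Twisted coefficients remove this problem, as they do in Heegaard Floer theory \cite{OS03,BG18}. We use the formalism of local systems and $W$-morphisms from \cite[\S22.6 and \S23.3]{KM07}.

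\begin{prop}\label{prop:nonzero}
There is a local system $\Gamma$ on the configuration space of $Y_-$, with a $W$-morphism to the constant system $\Z_2$ on that of $Y_+$, such that
\[
U\circ\Hf(W,\fs):\Hf_*(Y_-,\fs;\Gamma)\to\Hf_*(Y_+,\fs)
\]
is not zero.
\end{prop}

\begin{proof}
\emph{The local system.} By condition (2) of Definition \ref{def:adm}, $H^1(W;\Z)$ injects into $H^1(Y_-;\Z)$. Call its image $K$. Let $\mathbb{T}$ be the torus of flat spin$^c$ connections on $Y_-$, and let $\widehat{\mathbb{T}}\to\mathbb{T}$ be the cover with fundamental group $K$. Then
\[
\widehat{\mathbb{T}}\cong(S^1)^{b_1(W)}\times\R^d,\qquad d:=b_1(Y_-)-b_1(W).
\]
The flat spin$^c$ connections on $W$ form a torus $\mathbb{T}_W$. Restriction to $Y_-$ lifts to a homotopy equivalence $\iota:\mathbb{T}_W\to\widehat{\mathbb{T}}$.

Let $\mathfrak{a}$ and $\mathfrak{b}$ be configurations on $Y_-$ and $Y_+$. Since $b_1(Y_+)=0$, the set of homotopy classes of $W$-paths from $\mathfrak{a}$ to $\mathfrak{b}$ in $\fs$ does not depend on $\mathfrak{b}$. It is the fibre over $\mathfrak{a}$ of the cover associated with $K$. Let $\Gamma(\mathfrak{a})$ be the space of all $\Z_2$-valued functions on this set. The $W$-morphism attached to a class $z$ is evaluation at $z$. Only finitely many classes contribute to each matrix coefficient of the cobordism map, because $c_1(\fs)$ is torsion and so all classes have the same topological energy.

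\emph{A cycle.} We first work with $\Hb$, which is built from reducible solutions alone. Perturb the equations on $Y_-$ by a small Morse function on $\mathbb{T}$, as in \cite[\S35.1]{KM07}. The generators are pairs $(q,i)$, where $q\in\mathbb{T}$ is a critical point and $i\in\Z$ labels an eigenvalue of the Dirac operator. Up to an overall shift, $(q,i)$ has degree $\operatorname{ind}(q)+2i$.

The differential strictly lowers $\operatorname{ind}(q)$, and the part lowering it by one is the Morse differential. So the filtration by $\operatorname{ind}(q)$ gives a spectral sequence with second page $H_*(\mathbb{T};\Gamma)\otimes\Z_2[U,U^{-1}]$. Now $H_*(\mathbb{T};\Gamma)$ is the locally finite homology of $\widehat{\mathbb{T}}$. It vanishes below degree $d$, and in degree $d$ it is generated by $[\mathrm{pt}\times\R^d]$. All later differentials vanish on this lowest column. Hence for each $i$ there is a homogeneous cycle
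\[
x_i=(c,i)+(\text{terms with }\operatorname{ind}(q)<d),
\]
where $c$ is a Morse cycle representing $[\mathrm{pt}\times\R^d]$.

\emph{Its image.} On $Y_+$ there is one flat connection, and $\Hb_*(Y_+,\fs)\cong\Z_2[U,U^{-1}]$. Since $b^+(W)=0$, the unperturbed abelian equation on $W$ with cylindrical ends is cut out transversally, and its finite energy solutions form the torus $\mathbb{T}_W$. After the small perturbation, the abelian solutions that are asymptotic to $q$, in the class given by a lift $\hat q\in\widehat{\mathbb{T}}$, are parametrised by the preimage under $\iota$ of the unstable manifold of $\hat q$. Generically this preimage is a manifold of dimension $\operatorname{ind}(q)-d$. It is therefore empty for the lower terms of $x_i$.

For $\operatorname{ind}(q)=d$ it is finite. Over each of its points, the reducible moduli space of dimension zero is the projectivised kernel of a surjective Dirac operator of complex index one. That is a single point, exactly as in the proof of \cite[Proposition 39.1.2]{KM07}. So $\Hb(W,\fs)[x_i]$ is the generator in the appropriate degree, multiplied by the intersection number of $\iota(\mathbb{T}_W)$ with $\mathrm{pt}\times\R^d$. This number is $1$, because $\iota$ is a homotopy equivalence.

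\emph{Conclusion.} The natural map $p_*:\Hf_*\to\Hb_*$ commutes with $U$ and with cobordism maps. It is onto in all sufficiently negative degrees, since the third group in its long exact sequence is bounded below. For $i\ll0$, choose $\hat x$ with $p_*\hat x=[x_i]$. Then
\[
p_*\bigl(U\,\Hf(W,\fs)\hat x\bigr)=U\,\Hb(W,\fs)[x_i]\ne0 .\qedhere
\]
\end{proof}

\subsection{From solutions to curves}

Suppose now that $(W,\omega)$ is a symplectic cobordism between connected contact manifolds $(Y_\pm,\alpha_\pm)$ with non-degenerate contact forms. Write $\fs=\fs_\omega\otimes E$, where $\fs_\omega$ is the canonical spin$^c$ structure and $E$ is a line bundle. Assume that $\omega=d\lambda$, where
\begin{equation}\label{eq:weak}
\lambda|_{Y_+}=\alpha_+,\qquad \lambda|_{Y_-}=\alpha_-+\beta,\qquad d\beta=0,\qquad \langle[\beta]\smile c_1(E),[Y_-]\rangle=0 .
\end{equation}
Let $J$ be a compatible almost complex structure on the completion of $W$ that is \emph{cobordism-admissible} in the sense of \cite{HT13}. This restricts $J$ only near $\partial W$ and on the ends.

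Hutchings and Taubes study the Seiberg--Witten equations perturbed by a large multiple $r$ of the contact forms and of the symplectic form. A solution consists of a connection $A$ on $E$ and a spinor, whose component in $E$ we denote by $\varphi$. A solution on $Y_\pm$ has \emph{energy} $i\int\alpha_\pm\wedge F_A$. We use two of their results, which build on \cite{Tau10}.
\begin{description}
\item[(HT1)] For each $\sigma\in\Hf^*(Y_+,\fs)$ there is a number $L$, depending only on $\sigma$ and $\alpha_+$, such that for all large $r$ the class $\sigma$ is represented by a sum of irreducible solutions of energy less than $2\pi L$ \cite[\S\S2--3]{HT13}.
\item[(HT2)] Let $r_k\to\infty$. Suppose we are given solutions on the completion of $W$, with parameter $r_k$ and bounded index, whose limits on $Y_+$ have energy less than $2\pi L$. Then a subsequence of the zero sets $\varphi_k^{-1}(0)$ converges on compact sets to a possibly empty $J$-holomorphic curve. With suitable multiplicities, this curve is dual to $c_1(E)$ and its positive ends have total action at most $L$ \cite[Proposition 5.2 and \S7]{HT13}.
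\end{description}

In \cite{HT13}, (HT2) is stated for $\beta=0$. The equations involve $\omega$ and $\alpha_\pm$, but not $\lambda$. As Hutchings observes in \cite[proof of Theorem 2.3]{Hut11}, the global primitive enters the proof only through Stokes' theorem, which expresses $i\int_W\omega\wedge F_A$ as a difference of energies. In our situation the additional boundary term is
\[
i\int_{Y_-}\beta\wedge F_A=2\pi\langle[\beta]\smile c_1(E),[Y_-]\rangle=0 .
\]
Hutchings obtains this vanishing from the hypothesis $c_1(E|_{Y_-})=0$, and we obtain it from \eqref{eq:weak}. So (HT2) holds under \eqref{eq:weak}.

The next proposition is the point-constrained form of the `holomorphic curves axiom' of \cite{HT13}. It is used for fillings in \cite{Hut22}. We include the deduction to show that local coefficients do not affect it.

\begin{prop}\label{prop:curves}
Assume \eqref{eq:weak}. Suppose that $\sigma\in\Hf^*(Y_+,\fs)$ pairs non-trivially with $U\,\Hf(W,\fs)\hat x$, for some class $\hat x$ with local coefficients on $Y_-$. Let $L$ be as in \textup{(HT1)}. Then for every cobordism-admissible $J$ and every $p\in\operatorname{int}W$, there is a $J$-holomorphic curve $C$ through $p$ with
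\[
\int_{C\cap W}\omega\le L .
\]
\end{prop}

\begin{proof}
The pairing does not depend on the metric or the perturbations, so we compute it from the equations with parameter $r$. Represent $\sigma$ as in (HT1). The map $U\circ\Hf(W,\fs)$ is obtained by evaluating, on the two-dimensional moduli spaces, the Euler class of the line bundle defined by the fibre $E_p$. This bundle has the section $\varphi\mapsto\varphi(p)$; see \cite[\S25.3]{KM07} and \cite[Part V]{Tau10}. Local coefficients only assign weights to the zeros of this section.

As the pairing is non-zero, for every large $r$ there is a possibly broken solution of total index two that ends at a generator of energy less than $2\pi L$ and has $\varphi(p)=0$. Its level in the completion of $W$ has index between zero and two. The limit of that level on $Y_+$ also has energy less than $2\pi L$, since such generators span a subcomplex. By (HT2) we obtain a curve $C$ through $p$.

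Count $C$ with its multiplicities, and apply Stokes' theorem, after moving $\partial W$ slightly if it is not transverse to $C$:
\[
\int_{C\cap W}\omega=\int_{C\cap Y_+}\alpha_+-\int_{C\cap Y_-}\alpha_--\int_{C\cap Y_-}\beta .
\]
The first integral is at most $L$, and the second is non-negative. The third vanishes by \eqref{eq:weak}, because $C\cap Y_-$ is dual to $c_1(E)$.
\end{proof}

\subsection{Cycles in the shell}

We return to the situation of Section \ref{sec:cut}.

\begin{prop}\label{prop:shell}
There is a constant $L$ with the following property. For every compatible almost complex structure $J$ on $\cS$ and every $s_0\in(a,b)$, there is a $J$-cycle $T$ in $Y\times(a,b)$ with $T(\omega)\le L$ whose support meets either every level in $(a,s_0]$ or every level in $[s_0,b)$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:adm} and \ref{lem:spinc} and Proposition \ref{prop:nonzero}, there are a spin$^c$ structure $\fs$ on $W_\rho$ with torsion first Chern class and a class $\sigma$ as in Proposition \ref{prop:curves}. These data depend only on the diffeomorphism type of $W_\rho$ relative to $Y_+$. So $\sigma$, and with it $L$, can be chosen independently of $\rho$.

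We check \eqref{eq:weak}. Here $\beta$ is the restriction of the closed form $\lambda-\lambda_{N_\rho}$. Since $c_1(\fs)=c_1(TX)+2c_1(E)$ is torsion,
\[
\langle[\beta]\smile c_1(E),[\partial N_\rho]\rangle=-\tfrac12\langle[\beta]\smile c_1(TX),[\partial N_\rho]\rangle .
\]
The right-hand side is zero, because both classes extend over $N_\rho$.

Let $p=(y_1,s_0)$ with $y_1\neq y_0$. For small $\rho$, choose a cobordism-admissible almost complex structure for $W_\rho$ that equals $J$ on the part of $\cS$ at distance more than $2\rho$ from $\gamma$. Proposition \ref{prop:curves} gives a curve through $p$ with area at most $L$ in $W_\rho$. Let $\rho\to0$. By (C2), a subsequence converges on compact subsets of $(Y\times(a,b))\setminus\gamma$ to a $J$-cycle $T$ with $T(\omega)\le L$ and $p\in\operatorname{supp}T$. By Lemma \ref{lem:arc}, $T$ is a $J$-cycle in all of $Y\times(a,b)$.

Suppose that $\operatorname{supp}T$ misses two levels $s'<s_0<s''$. Then the part $T'$ of $T$ between these levels is a non-zero $J$-cycle with compact support. This gives $0<T'(\omega)=T'(d\lambda)=0$, a contradiction.
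\end{proof}

\section{Stretching the shell}\label{sec:stretch}

Write $s=H$ for the second coordinate on $\cS=Y\times[a,b]$. Define
\[
\alpha:=i_{\partial_s}\omega,\qquad \xi:=\ker ds\cap\ker\alpha,\qquad \omega_\xi:=\omega-ds\wedge\alpha .
\]
Then $\alpha(X_H)=1$ and $\alpha(\partial_s)=0$. The tangent bundle is the $\omega$-orthogonal sum of $\operatorname{span}(\partial_s,X_H)$ and $\xi$, and the first summand is the kernel of $\omega_\xi$. Fix a compatible complex structure $j$ on $\xi$. For $n\in\mathbb{N}$, define a compatible almost complex structure $J_n$ on $\cS$ by
\[
J_n\partial_s=nX_H,\qquad J_n|_\xi=j .
\]
Both $ds\wedge\alpha$ and $\omega_\xi$ are non-negative on $J_n$-complex lines.

Note that $\tau$ is lower semicontinuous, by the Arzel\`a--Ascoli theorem and the fact that $X_H$ has no zeros. In particular it is measurable.

\begin{prop}\label{prop:period}
Let $I\subset(a,b)$ be an open interval. Suppose that for infinitely many $n$ there is a $J_n$-cycle $T_n$ in $Y\times(a,b)$ with $T_n(\omega)\le L$ whose support meets every level in $I$. Then $\int_I\tau(s)\,ds\le L$.
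\end{prop}

\begin{proof}
Let $\mu_n$ be the push-forward under $H$ of the $\omega$-area measure of $T_n$. After passing to a subsequence, $\mu_n$ converges weakly to a measure $\mu$ on $[a,b]$ of mass at most $L$. By Lebesgue's differentiation theorem, the limit
\[
m(e):=\lim_{r\to0}\frac{\mu([e-r,e+r])}{2r}
\]
exists for almost every $e\in I$, and $\int_Im\le L$. It suffices to prove that $\tau(e)\le m(e)$ whenever the limit exists and is finite.

\emph{Choosing windows.} Let $r_k\to0$. Choose $n_k$ so large that $r_kn_k\to\infty$ and
\[
\mu_{n_k}([e-r_k,e+r_k])\le\mu([e-r_k,e+r_k])+r_k/k .
\]
The interval $[e-r_k,e+r_k]$ contains at least $2r_kn_k-1$ disjoint open intervals of length $1/n_k$. Let $I_k=(s_k,s_k+1/n_k)$ be one with the least $\mu_{n_k}$-measure. Then $s_k\to e$ and
\begin{equation}\label{eq:window}
\limsup_{k\to\infty}\ n_k\,\mu_{n_k}(I_k)\le m(e).
\end{equation}

\emph{The limit.} Use the coordinate $t=n_k(s-s_k)$ to identify $Y\times I_k$ with $Y\times(0,1)$, and let $S_k$ be the restriction of $T_{n_k}$. In these coordinates $J_{n_k}\partial_t=X_H$. The data $X_H,\alpha,\xi,j,\omega_\xi$ converge smoothly to their values on the level $e$, which do not depend on $t$. We keep the same names for the limits. So $J_{n_k}$ converges to a translation-invariant almost complex structure $J_\infty$.

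Use the Hermitian metrics with fundamental form $dt\wedge\alpha+\omega_\xi$. Since $dt=n_k\,ds$, we have
\[
\operatorname{mass}(S_k)\le n_k\,\mu_{n_k}(I_k),\qquad S_k(\omega_\xi)\le\mu_{n_k}(I_k)\to0 .
\]
By \eqref{eq:window} and (C2), a subsequence converges to a $J_\infty$-cycle $S$ of mass at most $m(e)$ with $S(\omega_\xi)=0$. The support of each $S_k$ meets the compact set $Y\times\{\frac12\}$, so $S\ne0$.

\emph{The limit consists of closed orbits.} The only complex line on which $\omega_\xi$ vanishes is $\operatorname{span}(\partial_t,X_H)$. Hence the unit tangent $2$-vector of $S$ is $\partial_t\wedge X_H$ almost everywhere. Let $\nu=\|S\|$, and let $f\in C_0^\infty(Y\times(0,1))$. Since $S$ is closed and $i_{\partial_t}d\alpha=0$,
\[
0=S(d(f\,dt))=-\int X_Hf\,d\nu,\qquad 0=S(d(f\alpha))=\int\partial_tf\,d\nu .
\]
Thus $\nu$ is invariant under $X_H$ and $\partial_t$. Its support is therefore $Z\times(0,1)$, where $Z\subset Y\times\{e\}$ is a non-empty compact set invariant under the Hamiltonian flow.

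By (C1), the two-dimensional Hausdorff measure of $Z\times(0,1)$ is at most the mass of $S$, and hence at most $m(e)$. The vector field $X_H$ has unit length. So an injective orbit segment of duration $\ell$ in $Z$ contributes area $\ell$ to $Z\times(0,1)$. It follows that every orbit in $Z$ is periodic, with period at most $m(e)$. Therefore $\tau(e)\le m(e)$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be the constant from Proposition \ref{prop:shell}, and fix $s_0\in(a,b)$. Apply that proposition to each $J_n$. One of its two alternatives occurs for infinitely many $n$. By Proposition \ref{prop:period},
\[
\int_a^{s_0}\tau(s)\,ds\le L\qquad\text{or}\qquad\int_{s_0}^b\tau(s)\,ds\le L .
\]
By monotone convergence, the set of $s_0\in[a,b]$ satisfying the first inequality is a closed interval containing $a$. Likewise, the set satisfying the second is a closed interval containing $b$. These two intervals cover $[a,b]$, so they have a point in common. Hence $\int_a^b\tau(s)\,ds\le2L$.
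\end{proof}

\end{document}
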